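\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{definition}[problem]{Definition}
\DeclareMathOperator{\DPP}{DPP}
\DeclareMathOperator{\CSPP}{CSPP}
\newcommand{\iv}[2]{\langle #1,#2\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}

\title[A bijective proof of the Andrews and Macdonald conjectures]{A bijective proof of the Andrews and Macdonald conjectures on plane partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give bijective proofs of the product formulas for the generating functions of descending plane partitions and of cyclically symmetric plane partitions. These formulas were conjectured by Andrews and by Macdonald, and proved by Mills, Robbins and Rumsey with determinants. We also treat the refinement by the number of maximal parts of a descending plane partition. Our bijections preserve weights, run in polynomial time, and use neither signs nor the involution principle. They change the order by one through a sequence of local moves, and so they provide an analogue of domino shuffling for both families. In particular, we obtain a sign-free bijective derivation of the numbers $\prod_{i=0}^{n-1}(3i+1)!/(n+i)!$.
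\end{abstract}

\maketitle

\section{Introduction}

Alternating sign matrices (ASMs), descending plane partitions (DPPs) and totally symmetric self-complementary plane partitions are all counted by
\begin{equation}\label{eq:asm}
\prod_{i=0}^{n-1}\frac{(3i+1)!}{(n+i)!}.
\end{equation}
This poses two bijective problems: to relate the families to each other, and to explain why any one of them is counted by a product. Fischer and Konvalinka \cite{FK1,FK2} answered both for ASMs and DPPs by turning a computational proof into operations on signed sets; see also \cite{Ino}. Their maps are composed by the Garsia--Milne involution principle, and the product comes out of a signed version of Cramer's rule.

In this paper we solve the second problem for DPPs without signs. We do this for the $q$-analogue of \eqref{eq:asm} conjectured by Andrews, for its refinement, and for Macdonald's conjecture on cyclically symmetric plane partitions. Andrews \cite{And} proved the two unrefined formulas for $q=1$, and Mills, Robbins and Rumsey \cite{MRR82} proved all three. Their proof of the refinement is the starting point of the ASM--DPP relation; see \cite{Bre,Kra16} for the history. To our knowledge, no bijective proof of these $q$-identities was known, and no sign-free bijective proof of \eqref{eq:asm} was known for any of the three families.

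Recall that a \emph{column strict shifted plane partition} (CSSPP) is a shifted array of positive integers with weakly decreasing rows and strictly decreasing columns. It is a DPP if the first part of every row exceeds the length of that row and does not exceed the length of the row above. A plane partition is \emph{cyclically symmetric} if its set of cubes is invariant under $(i,j,k)\mapsto(j,k,i)$. Throughout, $q=t^3$. We use the following weighted sets.
\begin{itemize}
\item $\DPP_n$ is the set of DPPs with parts at most $n$, weighted by $q^{\text{sum of parts}}$. The subset of those with exactly $j$ parts equal to $n$ is $\DPP_n^j$.
\item $\CSPP_n$ is the set of cyclically symmetric plane partitions in the $n\times n\times n$ box, weighted by $t^{\text{number of cubes}}$.
\item $[k]=\{0,1,\dots,k-1\}$, where $\ell$ has weight $q^\ell$, and $[k]!=[1]\times\dots\times[k]$. We write $[k]_t$ if $\ell$ has weight $t^\ell$ instead.
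\end{itemize}
The letter $W$ always denotes a non-empty product of sets $[k]$ which is specified by the construction and depends only on the parameters. It appears on both sides of our bijections and cancels from the generating functions. We adopt the Problem--Construction terminology of \cite{FK1,FK2}, since the results are the maps themselves.

\subsection*{The DPP enumeration}

\begin{problem}\label{prob:dpp}
Given $m\ge1$, construct a weight-preserving bijection
$$\DPP_{m+1}\times\prod_{i=m+1}^{2m}[i]\times W\longrightarrow \DPP_m\times\prod_{i=2m+2}^{3m+1}[i]\times W.$$
\end{problem}

For $m=2$ this proves $(1+q^2+q^3+q^4+q^5+q^6+q^8)[3][4]=(1+q^2)[6][7]$, where we identify a weighted set with its generating function. Since $\DPP_1$ contains only the empty array, iteration proves Andrews' conjecture
$$\DPP_n=\prod_{i=0}^{n-1}\frac{[3i+1]!}{[n+i]!}.$$

\begin{problem}\label{prob:ref}
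Given $0\le j<n$, construct a weight-preserving bijection
\begin{multline*}
\DPP_n^j\times[j]!\times[n-1-j]!\times[2n-2]!\times W\\
\longrightarrow q^{nj}\DPP_{n-1}\times[n+j-1]!\times[2n-2-j]!\times W.
\end{multline*}
\end{problem}

This is the weighted counterpart for DPPs of the main problem of \cite{FK2}.

\subsection*{The CSPP enumeration}

\begin{problem}\label{prob:cspp}
Given $m\ge1$, construct a weight-preserving bijection
$$\CSPP_m\times[3m-2]_t\times\prod_{i=m}^{2m-2}[i]\times W\longrightarrow
\CSPP_{m-1}\times[3m-1]_t\times\prod_{i=2m}^{3m-2}[i]\times W.$$
\end{problem}

Iteration proves Macdonald's conjecture in the form
$$\CSPP_n=\prod_{i=1}^n\frac{1-t^{3i-1}}{1-t^{3i-2}}\ \prod_{i=0}^{n-1}\frac{[3i+1]!}{[n+i]!}.$$

The bijections for Problems~\ref{prob:dpp} and~\ref{prob:cspp} are ordinary compositions of $O(m^2)$ moves, and the one for Problem~\ref{prob:ref} needs $O(n^3)$ moves. No move involves counting or ranking plane partitions. The essential move splits an interval of integers in two.

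Read backwards, the bijections are growth algorithms. Fix a real $q>0$ and choose the components on the right of Problem~\ref{prob:dpp} independently, with probabilities proportional to their weights. The components of the preimage are then independent and distributed according to their weights as well. Thus $O(n^3)$ moves produce an exact sample from $\DPP_n$, and likewise from $\CSPP_n$.

The closest earlier constructions are domino shuffling \cite{EKLP,Pro}, Krattenthaler's bijective proof of the hook-content formula \cite{Kra99}, and the shuffling algorithm of Borodin and Gorin \cite{BG}. The last two apply to boxed plane partitions without symmetry. Our square move is a labelled version of the urban renewal of Kuperberg and Propp \cite{Pro}, and we read a bipartite graph as a system of linear relations as in \cite{AGPR}. What is new is a sequence of such moves that is compatible with the cyclic symmetry.

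We do not construct a sign-free bijection between ASMs and DPPs. Composed with our maps, any such bijection gives a sign-free proof of the ASM theorem. Schlosser \cite{Sch} has announced one, but we make no use of it.

\subsection*{Structure of the paper}
Section~\ref{sec:sys} introduces systems and their moves, and Section~\ref{sec:pp} encodes both families as matchings of a system. In Section~\ref{sec:sweep} we combine the moves into three sweeps. The three main problems are solved in Sections~\ref{sec:dpp}--\ref{sec:cspp}.

\section{Weighted sets and systems}\label{sec:sys}

A \emph{weighted set} is a finite set in which every element has an integer power of $t$ as its weight. We write disjoint unions as sums and Cartesian products as products. A monomial stands for a one-element set. For integers $i,j$, the \emph{interval} $\iv ij=\iv ji$ consists of the integers $\ell$ with $\min(i,j)\le\ell<\max(i,j)$, where $\ell$ has weight $q^\ell$. By translation we identify $\iv i{i+k}$ with $q^i[k]$ for $k\ge0$.

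\begin{definition}
A \emph{form} is a formal sum $\sum_v C_v\,v$, where the $v$ are variables and the coefficients $C_v$ are weighted sets. A \emph{system} is a finite set of variables together with a finite list of forms in them. In a \emph{matching} of a system, every form picks a variable $v$ and a \emph{label} from its coefficient $C_v$, in such a way that every variable is picked exactly once. The weight of a matching is the product of the weights of its labels. The set of matchings of $\cS$ is $M(\cS)$.
\end{definition}

To set a variable to zero means to delete it from the system. If $U$ and $V$ are non-empty products of intervals and sets $[k]_t$, we write
$$\cS\approx\frac VU\,\cS'$$
when we have constructed a bijection $M(\cS)\times U\times W\to M(\cS')\times V\times W$ that multiplies all weights by the same monomial. We call $V/U$ the \emph{factor}, and use the same notation for weighted sets. Such bijections are composed in the ordinary way, with unused components carried along. The factors then multiply, and cancelling an interval from a factor means moving it into $W$.

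In each of the three main problems, the two sides have the same smallest weight. The monomial is therefore $1$ in the end, and we need not keep track of it.

The following four moves, and their inverses, are immediate from the definition.
\begin{itemize}
\item \emph{Scaling.} Multiplying a form or a variable by a monomial has factor $1$. Multiplying a form by a non-empty interval $K$ has factor $1/K$.
\item \emph{Pruning.} Suppose that a form contains the term $Kv$, and that either it has no other term or $v$ occurs in no other form. Then it must pick $v$. Deleting the form and setting $v$ to zero has factor $K$.
\item \emph{Contraction.} Suppose that $v$ occurs only in the two forms $Kv+P$ and $K'v+Q$, and not in $P$ or $Q$. Exactly one of them picks $v$. Deleting $v$ and replacing both forms by $K'P+KQ$ has factor $1$.
\item \emph{Gauge.} Suppose that some $e$ forms involve only variables from a set of $e+h$ variables. The other forms then pick exactly $h$ of these variables. If all coefficients of these variables in the other forms are multiples of an interval $K$, then removing $K$ from these coefficients has factor $K^h$. The $h$ labels from $K$ are listed in the order of the forms that picked them.
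\end{itemize}

The fifth move is the \emph{square move}.

\begin{problem}\label{prob:square}
Let the non-empty interval $K$ be the disjoint union of $K_u$ and $K_v$. Let $d,u,v,w$ be distinct variables, some of which may be zero, and let $D=Cd$ for a weighted set $C$. Construct a bijection showing that the replacement of
$$D+Kv+K_vw,\qquad D+Ku+K_uw$$
by
$$u+v+w,\qquad D+K_vu+K_uv$$
has factor $K$.
\end{problem}

\begin{proof}[Construction]
We keep the choices of all other forms, the pair of variables picked by the two forms, and the label from $C$ if there is one. The remaining choices range over the following sets.
$$\begin{array}{c|cccccc}
\text{pair}&d,u&d,v&d,w&u,v&u,w&v,w\\\hline
\text{before}&K&K&K_u+K_v&KK&KK_v&KK_u\\
\text{after}&1&1&1&K_u+K_v&K_v&K_u
\end{array}$$
Since $K=K_u+K_v$, each set in the first line is $K$ times the set below it.
\end{proof}

\section{Plane partitions as matchings}\label{sec:pp}

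Fix a height $h\ge1$. For a family of variables $f(a,b)$, put
$$F_f(a,b)=f(a-1,b)+f(a,b)+q^af(a,b+1).$$
The \emph{lattice} $\cL_f(c)$ consists of the forms $F_f(a,b)$ with $0\le a\le c$ and $0\le b<h$, where $f(a,h)=0$. Its variables are the $f(a,b)$ with $-1\le a\le c$ and $0\le b<h$, so it has $h$ more variables than forms.

Let $(\mu,\tau)=(2,1)$ for DPPs and $(\mu,\tau)=(0,t)$ for CSPPs. The system $\cS_m$ consists of the lattice $\cL_f(m+\mu-1)$ of height $m$ and the \emph{seam}
$$H_r=f(-1,r)+\tau q^{r+\mu}f(r+\mu,0),\qquad 0\le r<m.$$
The next problem restates the usual lattice path encodings, compare \cite{Bre,Lal}.

\begin{problem}\label{prob:paths}
Construct a weight-preserving bijection from $M(\cS_m)$ to $\DPP_{m+1}$ if $\mu=2$, and to $\CSPP_m$ if $\mu=0$.
\end{problem}

\begin{proof}[Construction]
Attach $F_f(a,b)$ to the point $(a,b)$ and $H_r$ to $(-1,r)$. A matching is then a permutation of the points. Its non-trivial cycles consist of west steps, north steps of weight $q^a$, and jumps from $(-1,r)$ to $(r+\mu,0)$. Removing the jumps leaves disjoint paths. As they cannot cross, the path that starts at $(r+\mu,0)$ ends at $(-1,r)$.

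For this path, write down $e_0=r+\mu$, followed by the abscissas $e_1\ge\dots\ge e_r\ge0$ of its north steps. The weight of its cycle is $\tau q^{e_0+\dots+e_r}$. The next shorter path, with entries $e'_b$, avoids it if and only if $e'_b<e_{b+1}$ for all $b$. After adding $1$ to all entries we therefore obtain precisely the CSSPPs with rows of length at most $m$ in which every first part exceeds the length of its row by $\mu$.

For $\mu=2$, subtracting $1$ again and deleting zeros is the known bijection from these arrays to $\DPP_{m+1}$ \cite{MRR87}. For $\mu=0$, these arrays are known to encode $\CSPP_m$ \cite{MRR82}: the $i$-th row describes the cubes whose smallest coordinate is $i$, and there are $1+3(e_0+\dots+e_r)$ such cubes.
\end{proof}

\section{Three sweeps}\label{sec:sweep}

A sweep replaces a lattice in variables $g$ by a lattice in variables $f$. It depends on two integers $A$ and $B$. At the point $(a,b)$ we put $\xi=A-a$ and $\eta=B-b$, and define
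\begin{align*}
X(a,b)&=g(a,b)+\iv0\eta f(a,b)+q^a\iv\xi\eta f(a,b+1),\\
Y(a,b)&=g(a,b)+\iv0\eta f(a-1,b)+q^a\iv0\xi f(a,b+1),\\
Z(a,b)&=g(a,b)+\iv\xi\eta f(a-1,b)+\iv0\xi f(a,b).
\end{align*}
Note that $Y(A,b)=Z(A,b)$. The motivation for these forms is that if $f$ solves the recurrence $f(a,b)=f(a-1,b)+q^af(a,b+1)$, then so does $(1-q^\eta)f(a-1,b)+q^a(1-q^\xi)f(a,b+1)$.

One of the intervals $\iv0\xi$, $\iv\xi\eta$, $\iv0\eta$ is the disjoint union of the other two. We apply Problem~\ref{prob:square} with $D=g(a,b)$, and with $u,v,w$ equal to the three terms of $F_f(a,b)$ in a suitable order. This gives the following \emph{square moves at $(a,b)$}.
$$\begin{array}{c|c|c}
\text{condition}&\text{replacement}&\text{factor}\\\hline
0\le\xi\le\eta&X,Y\to F_f,Z&\iv0\eta\\
\eta\le0\le\xi&X,Z\to F_f,Y&\iv\xi\eta\\
\xi\le\eta\le0&Y,Z\to F_f,X&\iv0\xi
\end{array}$$

Next put
$$P=\iv0\eta f(a-1,b),\quad Q=q^a\iv0\xi f(a,b+1),\quad R=q^a\iv\xi{\eta-1}f(a-1,b+1).$$
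Since $\iv{\xi+1}\eta=q\iv\xi{\eta-1}$, we have
\begin{align*}
F_g(a,b)&=g(a-1,b)+g(a,b)+q^ag(a,b+1),& Y(a,b)&=g(a,b)+P+Q,\\
X(a-1,b)&=g(a-1,b)+P+R,& q^aZ(a,b+1)&=q^ag(a,b+1)+Q+R.
\end{align*}
Any two of these four forms share exactly one term. Contracting two of them thus gives the same result as contracting the other two, up to the coefficients of the contracted variables.

This yields the \emph{flip at $(a,b)$}. It applies to $F_g(a,b)$ and one of the other three forms, provided that their common variable occurs nowhere else. It replaces them by the remaining two forms, whose common variable is new. The factor is $1/K$, where $K$ is the coefficient of the new variable.

The next three problems take place inside an arbitrary larger system. We write $X(a,*)$ for the list of the forms $X(a,b)$ with $0\le b<h$.

\begin{problem}\label{prob:s1}
Let $A\ge1$ and $B\ge A+h-1$. Suppose that, of the variables of $\cL_g(A)$, only $g(-1,b)$ and $g(a,0)$ occur elsewhere. Construct
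$$\cL_g(A)\approx\frac{[B-h]!}{[B]!}\,\bigl(\cL_f(A-1),\ X(-1,*),\ Z(0,0),\dots,Z(A,0)\bigr).$$
\end{problem}

\begin{proof}[Construction]
Treat the rows $b=h-1,\dots,0$ in turn. For $b<h-1$, the previous row has left the forms $Z(a,b+1)$, $0\le a\le A$, and $g(a,b+1)$ occurs only there and in $F_g(a,b)$. Flip these pairs. This produces $X(a-1,b)$ and $Y(a,b)$ for $0\le a\le A$, with factor $[B-b]^{-A-1}$. For $b=h-1$ we have $Q=R=g(a,b+1)=0$, and the same result is obtained from the $F_g(a,b)$ alone by scaling and inverse contraction.

Now apply square moves at $(a,b)$ for $0\le a<A$, with factor $[B-b]^A$. We obtain row $b$ of $\cL_f(A-1)$, the form $X(-1,b)$, and the forms $Z(a,b)$ for $0\le a\le A$, the last one being $Y(A,b)$. The factor for this row is $1/[B-b]$.
\end{proof}

\begin{problem}\label{prob:s2}
Let $A\ge0>B$. Suppose that, of the variables $g$ and $f$, only $g(-1,b)$ and $f(a,0)$ occur outside the forms on the left. Construct
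$$\bigl(\cL_g(A),\ Z(0,0),\dots,Z(A,0)\bigr)\approx\frac{[A-B]!}{[h-B-1]!}\,\bigl(\cL_f(A-1),\ X(-1,*)\bigr).$$
\end{problem}

\begin{proof}[Construction]
Treat the rows $b=0,\dots,h-1$ in turn. At the start of row $b$, the forms $Z(a,b)$, $0\le a\le A$, are present. Flip $F_g(A,b)$ and $Y(A,b)=Z(A,b)$. Then, for $a=A-1,\dots,0$, apply the square move to $X(a,b)$ and $Z(a,b)$, and flip $F_g(a,b)$ and $Y(a,b)$. At that moment these are the only two forms containing $g(a,b)$.

We obtain row $b$ of $\cL_f(A-1)$, the form $X(-1,b)$, and the forms $Z(a,b+1)$. The flip at $(a,b)$ has factor $1/[A-B+1-a+b]$, and the square move has factor $[A-B-a+b]$. So the factor for this row is $1/[A-B+1+b]$.

The last row creates variables $f(a,h)$, which we have to remove. As $g(a,h)=0$, each of $Z(A,h),Z(A-1,h),\dots,Z(0,h)$ has a single term once its predecessors have been pruned. Pruning them sets all $f(a,h)$ to zero, with factor $[A-B+h]!/[h-B-1]!$.
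\end{proof}

\begin{problem}\label{prob:s3}
Let $c\ge0$, $B<0$ and $A\le B-h+1$. Suppose that, of the variables $g$ and $f$, only $g(c,b)$, $f(-1,b)$ and $f(a,0)$ occur outside the forms on the left. Construct
$$\bigl(\cL_g(c),\ X(-1,*),\ Z(0,0),\dots,Z(c,0)\bigr)\approx\frac{[c-A]!}{[-A-1]!}\,\bigl(\cL_f(c),\ X(c,*)\bigr).$$
\end{problem}

\begin{proof}[Construction]
Treat the columns $a=0,\dots,c$ in turn. The variable $g(a-1,b)$ occurs only in $X(a-1,b)$ and $F_g(a,b)$. Flip these $h$ pairs to obtain $Y(a,b)$ and $Z(a,b+1)$ for $0\le b<h$. Prune $Z(a,h)=\iv0\xi f(a,h)$. Finally, using the given form $Z(a,0)$, apply square moves at $(a,b)$ for $0\le b<h$. We obtain column $a$ of $\cL_f(c)$ and $X(a,*)$, with factor $[a-A]^{-h+1+h}$.
\end{proof}

This construction remains valid if some of the boundary variables $f(-1,b)$ and $f(a,0)$ are zero or are monomial multiples of each other, as long as no $F_f(a,b)$ contains the same variable twice.

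\section{Shuffling descending plane partitions}\label{sec:dpp}

We apply the three sweeps to $\cS_m$ one after the other. Between two sweeps, square moves along the seam turn the forms left by one sweep into those required by the next. Put
$$h=m,\qquad p=m+\mu,\qquad N=m+2p-1,\qquad k_r=m+p-1-r.$$
In this section $(\mu,\tau)=(2,1)$, but we keep $\mu$ and $\tau$ in the formulas for use in Section~\ref{sec:cspp}. The variables of $\cS_m$ are now called $f_0$.

\begin{proof}[Construction for Problem~\ref{prob:dpp}]
\emph{Step 1.} Apply Problem~\ref{prob:s1} with $(g,f)=(f_0,f_1)$, $A=p-1$ and $B=m+p-1$. The factor is $[p-1]!/[m+p-1]!$.

\emph{Step 2.} For $0\le a<\mu$, the variable $f_0(a,0)$ occurs only in $Z(a,0)$, which we prune. Contracting the remaining variables $f_0$ merges $X(-1,r)$, $H_r$ and $Z(r+\mu,0)$ into one form $E_r$. With
$$\alpha_r=f_1(-1,r),\qquad\beta_r=\tau q^{r-m}f_1(r+\mu-1,0),$$
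it reads
$$E_r=\iv0{k_r}\alpha_r+\iv{k_r}N\beta_r+q^{p-1}[m-1-r](\alpha_{r+1}+\beta_{r+1}),\qquad 0\le r<m.$$
For $1\le r<m$, use inverse contraction to replace the bracket $\alpha_r+\beta_r$ in $E_{r-1}$ by a new variable $\gamma_r$, and add the form $\alpha_r+\beta_r+\gamma_r$. Add this form for $r=0$ too, by inverse pruning.

For each $r$, apply the inverse of Problem~\ref{prob:square} to $\alpha_r+\beta_r+\gamma_r$ and $E_r$, with $(u,v,w)=(\alpha_r,\beta_r,\gamma_r)$ and $K=[N]$. Outside $\cL_{f_1}(p-2)$, every $\alpha_r$ and $\beta_r$ now has the coefficient $[N]$, which we remove by a gauge move. The total factor is $[N]^{-m}[N]^m=1$, and the forms outside the lattice are
\begin{gather}
\beta_r+\iv0{k_r}\gamma_r+q^{p-1}[m-1-r]\gamma_{r+1},\label{eq:a}\\
\alpha_r+\iv{k_r}N\gamma_r+q^{p-1}[m-1-r]\gamma_{r+1}.\label{eq:b}
\end{gather}

\emph{Step 3.} Write $\gamma_r=\tau q^{r-m-p}f_2(r+\mu-2,0)$, and take $(g,f)=(f_1,f_2)$, $A=p-2$, $B=-p$. Then \eqref{eq:a} equals $\tau q^{r-m}Z(r+\mu-1,0)$. Add the missing form $Z(0,0)$, with the new variable $f_2(-1,0)$, by inverse pruning. This has factor $1/[2m+2]$. Now apply Problem~\ref{prob:s2}, whose factor is $[2p-2]!/[m+p-1]!=[2m+2]$.

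\emph{Step 4.} Put
$$\alpha'_s=q^{-p-s}f_2(-1,s),\qquad\gamma'_s=q^{k_s}\gamma_s=\tau q^{-1}f_2(s+\mu-2,0).$$
The sweep has left the forms
\begin{equation}\label{eq:x}
X(-1,r)=\alpha_r+[p+r]\alpha'_r+[2p-1+r]\alpha'_{r+1}.
\end{equation}
Contract $\alpha_r$, which occurs only here and in \eqref{eq:b}. With $s=r+1$, the result is
$$E'_s=[p+s-1](\alpha'_{s-1}+\gamma'_{s-1})+\iv0{2p-2+s}\alpha'_s+\iv{s-m}0\gamma'_s,\qquad1\le s\le m.$$
Replace the bracket by a new variable $\delta_s$, and add the form $\alpha'_{s-1}+\gamma'_{s-1}+\delta_s$. As $\alpha'_m=0$, we have $E'_m=[m+p-1]\delta_m$. Prune it, so that $\delta_m=0$. Add $E'_0$, given by the same formula with a new variable $\delta_0$ in place of the bracket, by inverse pruning. These two moves have factor $[m+p-1]/[p-1]$.

For $0\le s<m$, apply the inverse of Problem~\ref{prob:square} to $\alpha'_s+\gamma'_s+\delta_{s+1}$ and $E'_s$, with $(u,v,w)=(\alpha'_s,\gamma'_s,\delta_{s+1})$ and
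$$K=\iv{s-m}{2p-2+s}=q^{s-m}[N-1].$$
Then remove $[N-1]$ by a gauge move for $\cL_{f_2}(p-3)$. As in Step~2, the factors cancel. The forms outside the lattice are now
\begin{gather}
q^{s-m}\gamma'_s+[p+s-1]\delta_s+[2p-2+s]\delta_{s+1},\label{eq:c}\\
q^{s-m}\alpha'_s+[p+s-1]\delta_s+q^{s-m}[m-s]\delta_{s+1}.\label{eq:d}
\end{gather}

\emph{Step 5.} Put
\begin{equation}\label{eq:glue}
f_3(s+\mu-3,0)=\tau^{-1}q^N\delta_s,\qquad f_3(-1,s)=q^{N+s}\delta_s.
\end{equation}
The two definitions of $f_3(-1,0)$ agree. Take $(g,f)=(f_2,f_3)$, $A=-m-p$ and $B=1-p$. Then \eqref{eq:c} equals $\tau q^{s-m-1}Z(s+\mu-2,0)$, and \eqref{eq:d} equals $q^{-m-p}X(-1,s)$. Apply Problem~\ref{prob:s3} with $c=p-3$. The factor is $[m+2p-3]!/[m+p-1]!$. Each $f_2(c,b)$ now occurs only in $X(c,b)$, which we prune. What remains is $\cL_{f_3}(p-3)$ with the identifications \eqref{eq:glue}.

\emph{Step 6.} This system is $\cS_{m-1}$, cut open along a different line. Indeed, put
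$$f(a+1,b-1)=q^{-b}f_3(a,b)\qquad(a\ge-1,\ b\ge1).$$
For $b\ge1$ we have $F_{f_3}(a,b)=q^bF_f(a+1,b-1)$, which gives all columns of the lattice of $\cS_{m-1}$ except column $0$. The form $F_{f_3}(0,0)$ is the only one containing $\delta_0$, and we prune it. Since $f(0,r)=q^N\delta_{r+1}$, the other forms of the bottom row are
\begin{equation}\label{eq:recut}
\tau F_{f_3}(r+\mu-1,0)=\tau q^{r+\mu}f(r+\mu,0)+f(0,r)+f(0,r+1),\qquad0\le r<m-1.
\end{equation}
The right-hand side is the contraction of $F_f(0,r)$ with $H_r$.

Multiplying the factors gives
\begin{equation}\label{eq:rho}
\cS_m\approx\rho_m\,\cS_{m-1},\qquad
\rho_m=\frac{[m+1]!}{[2m+1]!}\cdot\frac{[2m+1]}{[m+1]}\cdot\frac{[3m+1]!}{[2m+1]!}
=\frac{[2m+2]\cdots[3m+1]}{[m+1]\cdots[2m]}.
\end{equation}
Together with Problem~\ref{prob:paths}, this is the required bijection. Each sweep consists of $O(m^2)$ moves, and so does Step~6, while Steps~2 and~4 consist of $O(m)$ moves.
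\end{proof}

\section{The number of maximal parts}\label{sec:ref}

We keep $(\mu,\tau)=(2,1)$. For $1\le j\le m+1$, let $\cS_m^j$ consist of the lattice $\cL_f(m+1)$ of height $h=m+1$, the forms $H_0,\dots,H_{m-1}$, and the one-term form $f(m+1,j-1)$, which we call the \emph{dent}.

For an element of $\DPP_{m+2}^j$, the longest path in Problem~\ref{prob:paths} starts with $j-1$ north steps and then steps west to $(m+1,j-1)$. Removing this initial part gives a weight-preserving bijection
\begin{equation}\label{eq:dent}
\DPP_{m+2}^j\longrightarrow q^{(m+2)j}M(\cS_m^j).
\end{equation}

\begin{proof}[Construction for Problem~\ref{prob:ref}]
The cases $j=0$ and $n\le2$ are immediate. Let $n=m+2$ with $m\ge1$, and let $j\ge1$. We run Steps 1--6 on $\cS_m^j$ with the same values of $p,N,A,B$, but with $h=m+1$.

In the first two sweeps the dent is $g(A,j-1)$. As soon as the form
$$Z(A,j-1)=g(A,j-1)+\iv0\eta f(A-1,j-1)$$
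is present, we replace the dent by $f(A-1,j-1)$. Before and after this replacement, the dent and this form together pick both variables, so the factor is $\iv0\eta$. The sweep then continues as before. The steps change as follows.
\begin{itemize}
\item Step~1 has factor $[2m+2-j][m]!/[2m+1]!$. It leaves an additional form $X(-1,m)$. This is the only one containing $f_0(-1,m)$, and we prune it.
\item In Step~2 we multiply the dent by $[N]$ before the gauge move. The factor is $[N]^{-m-1}[N]^h=1$.
\item In Step~3 the factor of Problem~\ref{prob:s2} is now $1$, so the step has factor $[m+1+j]/[2m+2]$. We again prune $X(-1,m)$, the only form containing $\alpha_m$.
\item In Step~4 we keep $E'_m=[2m+1]\delta_m+[N-1]\alpha'_m$, and we multiply the dent by $[N-1]$. The gauge move turns $E'_m$ into \eqref{eq:d} for $s=m$. The step has factor $1/[m+1]$.
\item Step~5 has the same factor as before. At its end we prune the dent $f_2(m-1,j-1)$ and all $X(m-1,b)$ with $b\ne j-1$.
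\end{itemize}
Besides $\cL_{f_3}(m-1)$, there remains the rest of $X(m-1,j-1)$, namely
\begin{equation}\label{eq:two}
q^{-m-j}[m+j]\,f_3(m-1,j-1)+q^{-2m-2}[2m+1-j]\,f_3(m-1,j).
\end{equation}

Step~6 turns the lattice into the lattice and seam of $\cS_{m-1}^b$, which do not depend on $b$, with $F_f(0,m-1)$ and $f(-1,m-1)$ already pruned. Suppose that \eqref{eq:two} picks $f_3(m-1,b)$. If $b\ge1$, this is $q^bf(m,b-1)$, and by \eqref{eq:dent} such matchings contribute $q^{-mb}\DPP_{m+1}^b$ times the coefficient in \eqref{eq:two}. If $b=0$, it is $f(0,m-1)$. The top row can then be pruned from left to right, which leaves $\cS_{m-1}$. As $\DPP_m=\DPP_{m+1}^0$, the same formula holds. Altogether,
\begin{multline}\label{eq:rec}
\DPP_{m+2}^j\approx\rho_m\frac{[2m+2-j][m+1+j]}{[m+1][2m+1][2m+2]}\\
\times\Bigl(q^{2m+2-j}[m+j]\DPP_{m+1}^{j-1}+[2m+1-j]\DPP_{m+1}^j\Bigr),
\end{multline}
where the second summand is empty for $j=m+1$.

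By induction we have weight-preserving bijections for both summands. We bring them to a common denominator and a common $W$, and take their disjoint union. This transforms the bracket into
$$q^{(m+1)j}\,\frac{[m+j]!\,[2m+1-j]!}{[j]!\,[m+1-j]!\,[2m]!}\,\bigl(q^{m+1-j}[j]+[m+1-j]\bigr)\DPP_m .$$
The two intervals in parentheses are adjacent, and their union is $[m+1]$. Insert this into \eqref{eq:rec}, and use the inverse of \eqref{eq:rho} to replace $\rho_m\DPP_m$ by $\DPP_{m+1}$. We obtain
$$\DPP_{m+2}^j\approx\frac{[m+1+j]!\,[2m+2-j]!}{[j]!\,[m+1-j]!\,[2m+2]!}\,\DPP_{m+1},$$
as required. Each element passes through only one of the two summands, so it undergoes $O(n^3)$ moves in total.
\end{proof}

\section{Shuffling cyclically symmetric plane partitions}\label{sec:cspp}

Now $(\mu,\tau)=(0,t)$, so $p=m$ and $N=3m-1$. The two sides of the seam meet at its inner end, which corresponds to the axis of symmetry, and we need one more move there. Put $y=t^{3m-2}$ and define the weighted sets
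$$C_1=[2m-1]+y[m],\qquad C_2=C_1[m]+t[3m-1][m-1],\qquad C_3=C_1[2m-1].$$

\begin{problem}\label{prob:apex}
Let $u,v,d$ be distinct variables and let $e$ be a new variable. Construct a bijection showing that the replacement of
\begin{equation}\label{eq:old}
C_2u+C_3v,\qquad yu+v+[3m-2]d
\end{equation}
by
\begin{equation}\label{eq:new}
\begin{gathered}
q^{-m}u+t^{-1}[m-1]d+q^{-m}[m]e,\qquad q^{1-m}v+[m]e+q^{1-m}[m-1]d,\\
d+(1+t)e
\end{gathered}
\end{equation}
has factor $\kappa=[3m-1]_t[2m-1][3m-2]/[3m-2]_t$.
\end{problem}

\begin{proof}[Construction]
In both cases exactly two of $u,v,d$ are picked by the displayed forms. The choices range over the following sets $L$ before, and $q^{1-2m}L'$ after the replacement.
$$\begin{array}{c|ccc}
\text{pair}&u,v&v,d&u,d\\\hline
L&C_2+yC_3&C_3[3m-2]&C_2[3m-2]\\
L'&1+t&[m]+q^m(1+t^{-1})[m-1]&q^{m-1}[m]+(1+t)[m-1]
\end{array}$$
We have $q^m=t^2y$, $q^{2m-1}=ty^2$ and $q^{3m-2}=y^3$. Expanding the generating functions gives
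\begin{align*}
(1-q)C_1&=(1-ty)(1+y+ty),\\
(1-q)^2C_2&=(1-ty)(1-ty^2)(1+t+ty),\\
(1-q)^2(C_2+yC_3)&=(1-ty)(1-ty^2)(1+y+y^2)(1+t),\\
(1-q)^2\kappa&=(1-ty)(1-ty^2)(1+y+y^2).
\end{align*}
For the last two pairs, $(1-q)L'$ equals $(1-y)(1+y+ty)$ and $(1-y)(1+t+ty)$, respectively. Hence, for each pair, the sets
$$[3m-2]_t\times L\qquad\text{and}\qquad[3m-1]_t\times[2m-1]\times[3m-2]\times L'$$
have the same generating function. Each is a union of a bounded number of boxes of dimension at most four, with sides $O(m)$. We match their elements of equal weight in lexicographic order, which takes polynomial time, and keep the choices of all other forms.
\end{proof}

\begin{proof}[Construction for Problem~\ref{prob:cspp}]
We have $\CSPP_0=1$, $\CSPP_1=1+t$ and $\CSPP_2=1+t+t^4+t^7+t^8$, so for $m\le2$ the two sides can be matched by inspection. For $m\ge3$ we follow Steps 1--6 with these changes.

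Step~1 has factor $[m-1]!/[2m-1]!$. In Step~2 we have $\beta_0=tq^{-m}\alpha_0$. We do not introduce $\gamma_0$, and instead of the square move for $r=0$ we multiply $E_0$ by $[N]$. The factor is still $1$. After the gauge move we have \eqref{eq:a} and \eqref{eq:b} for $r\ge1$, together with
\begin{equation}\label{eq:e0}
C_1\alpha_0+q^{m-1}[3m-1][m-1]\gamma_1.
\end{equation}

In Step~3 the forms \eqref{eq:a} already supply all of $Z(0,0),\dots,Z(A,0)$. The factor is $[2m-2]!/[2m-1]!=1/[2m-1]$.

In Step~4 we obtain $E'_s$ and $\alpha'_{s-1}+\gamma'_{s-1}+\delta_s$ for $2\le s\le m$. Since $\gamma'_1=y\alpha'_0$, contracting $\alpha_0$ in \eqref{eq:x} and \eqref{eq:e0} gives $C_2\alpha'_0+C_3\alpha'_1$. Prune $E'_m$, with factor $[2m-1]$, and do not add $E'_0$. Apply the square moves for $2\le s<m$. Multiply the two remaining forms, $C_2\alpha'_0+C_3\alpha'_1$ and $\alpha'_1+\gamma'_1+\delta_2$, by $[N-1]$, and apply the gauge move. The powers of $[N-1]$ cancel.

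We now have \eqref{eq:c} and \eqref{eq:d} for $2\le s<m$, together with \eqref{eq:old} for $(u,v,d)=(\alpha'_0,\alpha'_1,\delta_2)$. Apply Problem~\ref{prob:apex}, and put $\delta_1=e$ and $\delta_0=t^{-1}\delta_2$. The first two forms of \eqref{eq:new} are then \eqref{eq:d} for $s=0$ and $s=1$, and the two definitions of $f_3(-1,0)$ in \eqref{eq:glue} agree. Hence Step~5 applies, with factor $[3m-3]!/[2m-1]!$.

In Step~6 nothing is pruned. The bottom row gives \eqref{eq:recut} for $r\ge1$. For $r=0$ the right-hand side of \eqref{eq:recut} is $(1+t)f(0,0)+f(0,1)$, which is $q^N$ times the third form of \eqref{eq:new}. So we arrive at $\cS_{m-1}$, with total factor
$$\frac{[m-1]!}{[2m-1]!}\cdot\kappa\cdot\frac{[3m-3]!}{[2m-1]!}
=\frac{[3m-1]_t}{[3m-2]_t}\cdot\frac{[2m]\cdots[3m-2]}{[m]\cdots[2m-2]}.$$
Problem~\ref{prob:paths} completes the construction.
\end{proof}

\section{Concluding remarks}

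The three sweeps have a common origin. In Kuperberg's algebraic model \cite{Kup}, boxed plane partitions are counted by the determinant of multiplication by $x_1+x_2+x_3$ between two graded pieces of a truncated polynomial ring. The operators $\partial_1-\partial_2$, $\partial_2-\partial_3$ and $\partial_3-\partial_1$ commute with this multiplication, and their product is cyclically symmetric. Each sweep was modelled on one of these operators, and the moves along the seam on the fact that they commute with each other.

Fischer and Konvalinka ask when a computational proof can be made bijective. In the present case this is possible without signs because the computation can be arranged so that each step replaces a few linear relations by equivalent ones, with no cancellation in their maximal minors. We do not know whether the same can be done for totally symmetric plane partitions or their self-complementary subclass, where the paths have free ends. It would be of particular interest to perform the sweeps directly on ASMs, as the labels would then exhibit the statistic that corresponds to the sum of parts.

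\end{document}
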